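\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{prop}{Proposition}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}

\theoremstyle{definition}
\newtheorem{rem}[prop]{Remark}

\def\co{\colon\thinspace}

\newcommand{\C}{\mathbb C}
\newcommand{\CP}{\mathbb{C}\mathrm{P}}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Gr}{\mathrm{Gr}}

\begin{document}

\title[Subcritical polarisations and Poincar\'e duality]{Complements of
subcritical polarisations satisfy Poincar\'e duality}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that a subcritical Stein manifold can be the complement of a
Donaldson hypersurface only if it satisfies integral Poincar\'e duality
in some even dimension. The ambient symplectic manifold then has the
cohomology groups of a projective bundle over this complement. In the
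K\"ahler case we deduce that the manifold is a Fano fibration of large
index. This leads to the list of subcritical K\"ahler polarisations
up to complex dimension eight.
\end{abstract}

\subjclass[2020]{53D35, 53D40, 14J45, 32Q28}

\maketitle


\section{Polarisations and their complements}
Throughout, $(M,\omega)$ denotes a closed, connected symplectic manifold
of dimension $2n\geq 4$ with integral symplectic class. A
\textbf{polarisation} $(M,\Sigma)$ is given by a Donaldson hypersurface,
i.e.\ a symplectic submanifold $\Sigma$ Poincar\'e dual to a positive
multiple of~$[\omega]$. Removing a standard open tubular neighbourhood of
$\Sigma$ leaves a Liouville domain~$W$. Its boundary is a Boothby--Wang
bundle $p\co Y\rightarrow\Sigma$, so the Reeb flow on $Y$ is a free circle
action; see \cite[Proposition~5]{giro17} and \cite[Lemma~2.2]{dili19}.
Homology and cohomology have integer coefficients unless indicated
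otherwise.

We call the polarisation \textbf{subcritical} if the completion of $W$ is
isomorphic, as a Liouville manifold, to a subcritical Stein manifold of
finite type. Only two consequences of this will be used:
\begin{itemize}
\item[(S1)] $H_k(W)$ and $H^k(W)$ vanish for $k\geq n$;
\item[(S2)] the symplectic cohomology $SH^*(W)$ vanishes
\cite{ciel02,ritt13}.
\end{itemize}

The polarisation is \textbf{K\"ahler} if $\omega$ is a K\"ahler form and
$\Sigma$ a complex hypersurface. Then $L=\mathcal{O}_M(\Sigma)$ is ample,
and the completion of $W$ is the Liouville manifold underlying the affine
variety $M\setminus\Sigma$. By a \textbf{line} we mean a rational curve
$C\subset M$ with $L\cdot C=1$.


\section{The classification problem}
Subcritical K\"ahler polarisations were introduced by Biran and
Cieliebak~\cite{bici01}, who constructed many examples. McDuff and
Salamon~\cite[p.~504]{mcsa17} suggested investigating polarisations with
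subcritical complement for general symplectic manifolds. The basic problem
is to decide which manifolds $M$, and which complements $W$, can occur.

A rich source of examples was found by Biran and Jerby~\cite{bije13}.
If $M\subset\CP^N$ is \emph{dual defective}, meaning that its dual variety
has codimension $k+1\geq 2$, then every smooth hyperplane section defines a
subcritical polarisation. Dual defective manifolds are very special.
By Landman's parity theorem, $n-k$ is even, and Ein~\cite{ein86} showed that
$M$ is covered by lines of anticanonical degree $(n+k+2)/2$. In small
dimensions these manifolds are classified in~\cite{bfs92}. These results
rest on the projective geometry of the embedding.

Much less can be found in the literature on subcritical polarisations in
general. Geiges, Sporbeck and Zehmisch~\cite{gsz21} proved that the class of
$\Sigma$ is indivisible, as conjectured in~\cite{bici01}. Li and
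Zhou~\cite{lizh24} used Reeb dynamics to show that a K\"ahler polarisation
with complement $\C^n$ is $(\CP^n,\CP^{n-1})$.

Our first result says that $W$ always looks, cohomologically, like a closed
oriented manifold of even dimension. The evenness is a symplectic version of
Landman's theorem.

\begin{thm}
\label{thm:duality}
Let $(M,\Sigma)$ be a subcritical polarisation. Then there are an integer
$m$ with $0\leq 2m<n$ and a class $\mu\in H_{2m}(W)$ such that
\[ H^k(W)\longrightarrow H_{2m-k}(W),\qquad a\longmapsto a\cap\mu,\]
is an isomorphism for all~$k$. Moreover, as graded groups,
\[ H^*(M)\cong H^*(W\times\CP^{n-m})\quad\text{and}\quad
H^*(\Sigma)\cong H^*(W\times\CP^{n-m-1}).\]
\end{thm}

For instance, a symplectic manifold of dimension $6$ or $8$ with a
subcritical polarisation has the cohomology groups of $\CP^n$, or of the
product of $\CP^{n-1}$ with a closed oriented surface.

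In the K\"ahler case, the integer $m$ governs the algebraic geometry
of~$M$. Recall that the \emph{coindex} of a Fano manifold $F$ of index $c$
is $\dim_{\C}F+1-c$. We write $S_{10}$ for the ten-dimensional spinor
variety. Dimensions of algebraic varieties are complex dimensions.

\begin{thm}
\label{thm:kaehler}
Let $(M,\Sigma)$ be a subcritical K\"ahler polarisation, and set
$c=n-m+1$. Then $K_M+cL$ is nef and defines an elementary contraction
$\pi\co M\rightarrow B$ of fibre type. The general fibre $F$ is a Fano
manifold covered by lines, with Picard group generated by $L|_F$, of index
$c$ and coindex $j=m-\dim B$. One of the following holds:
\begin{itemize}
\item[(i)] $j=0$ and $F=\CP^{n-m}$;
\item[(ii)] $j=2$, the fibre $F$ is $\Gr(2,5)$ or a hyperplane section of
it, and $\dim B\leq\dim F-5$;
\item[(iii)] $j=3$, the fibre $F$ is $S_{10}$ or a linear section of it,
and $\dim B\leq\dim F-7$;
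\item[(iv)] $j\geq 4$, $b_{2j}(F)>b_{2j-2}(F)$, and
$\dim B\leq\dim F-2j-1$.
\end{itemize}
\end{thm}

Case (iv) requires $m\geq 4$, and hence $n\geq 9$.

\begin{cor}
\label{cor:list}
Let $(M,\Sigma)$ be a subcritical K\"ahler polarisation with $m\leq 3$;
this is automatic for $n\leq 8$. Then $(M,L)$ is of one of the following
types.
\begin{itemize}
\item[$m=0$:] $(\CP^n,\mathcal{O}(1))$.
\item[$m=1$:] A linear $\CP^{n-1}$-bundle over a curve, $n\geq 3$.
\item[$m=2$:] A linear $\CP^{n-2}$-bundle over a smooth surface, $n\geq 5$;
the Grassmannian $\Gr(2,5)$; or a hyperplane section of $\Gr(2,5)$.
\item[$m=3$:] A fibration over a threefold with general fibre
$(\CP^{n-3},\mathcal{O}(1))$, $n\geq 7$; a fibration over a curve with
general fibre $\Gr(2,5)$; or a linear section of $S_{10}$ of dimension
$7\leq n\leq 10$.
\end{itemize}
\end{cor}

No type can be dropped from these lists. For each $F$ in (i)--(iii) and each
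projective manifold $B$ of an allowed dimension (in case~(i) this means
$\dim B<\dim F$), the Segre embedding of $F\times B$ is dual
defective~\cite{weze94}, so it yields a subcritical polarisation
by~\cite{bije13}.

Two points remain open. We do not classify the fibres in case~(iv), which
include the Grassmannians $\Gr(2,2r+1)$, $r\geq 3$. Also, our proofs need
condition~(S2), so they say nothing about complements that merely have the
homotopy type of a subcritical Stein manifold.

The argument runs as follows. Symplectic cohomology is filtered by the
multiplicity of the Reeb orbits, and multiplication by one distinguished
class moves each step of the filtration isomorphically to the next. Classes
of this kind have been studied by Uebele~\cite{uebe19} and by Ganatra and
Pomerleano~\cite{gapo20,gapo21}. Under the homological condition~(S1), this
forces the unit, if it dies at all, to die at the very first step. The class
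that kills it turns out to be a fundamental class for~$W$.


\section{The filtration by multiplicity}
In this section $W$ may be any connected Liouville domain of dimension $2n$
with connected boundary $Y$ whose Reeb flow is a free circle action, scaled
to have period~$1$. Write $p\co Y\rightarrow\Sigma$ for the quotient map and
$\rho\co H^*(W)\rightarrow H^*(Y)$ for the restriction.

We recall the standard facts that we need, see \cite{cioa18,ritt13}.
All Floer groups are graded modulo~$2$ only, so there is no assumption on
$c_1(W)$. For $j\geq 0$ let $F_j$ be the Floer cohomology of a Hamiltonian on
the completion of $W$ whose slope at infinity lies strictly between $j$ and
$j+1$. Then
\[ F_0=H^*(W)\quad\text{and}\quad \varinjlim F_j=SH^*(W).\]
For $j\geq 1$ the action filtration gives an exact sequence
\begin{equation}
\label{eqn:les}
\cdots\longrightarrow F_{j-1}\longrightarrow F_j
\stackrel{q}{\longrightarrow} G_j
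\stackrel{\partial}{\longrightarrow} F_{j-1}\longrightarrow\cdots,
\end{equation}
where $G_j$ is the local Floer cohomology of the $j$-fold covered Reeb
orbits, and $\partial$ has odd degree. The pair-of-pants product
$F_i\otimes F_j\rightarrow F_{i+j}$ is associative and graded commutative,
and it equals the cup product on~$F_0$. Since it respects the action
filtration, multiplication by a homogeneous $x\in F_i$ also maps $G_j$ to
$G_{i+j}$. It commutes with~$q$, and with $\partial$ up to the sign
$(-1)^{|x|}$.

For complements of ample divisors, the next lemma is contained in the main
theorem of~\cite{gapo20}.

\begin{lem}
\label{lem:product}
There are isomorphisms $G_j\cong H^*(Y)$, $j\geq 1$, of $\Z_2$-graded
groups, under which $x\in F_i$ acts as the cup product with $\rho(x)$ if
$i=0$, and with $\pm q(x)$ if $i\geq 1$. The sign depends on $i$ and $j$
only.
\end{lem}

\begin{proof}
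Fix an upper bound $N$ for the indices under consideration. Let $r\geq 1$ be
the radial coordinate on the cylindrical end, so that the Hamiltonian flow of
$r$ is the circle action. Choose a convex function $h=h(r)$, extended by zero
over~$W$, whose derivative increases from $0$ to a constant in the interval
$(1,1+1/N)$, with $h''>0$ in between. Define $r_0$ by $h'(r_0)=1$, and set
$Y_0=\{r=r_0\}$. For $1\leq j\leq N$, the Hamiltonian $jh$ computes~$F_j$.
Its orbits of extremal action are the $j$-fold covered circles in~$Y_0$.
Their action is proportional to~$j$, and after a small perturbation they
generate the quotient complex that computes~$G_j$.

For $i,j\geq 1$, the product counts solutions $u$ of a small perturbation of
\[ (du-X_h\otimes\gamma)^{0,1}=0\]
on a pair of pants~$S$. Here $\gamma$ is a closed $1$-form equal to
$i\,d\theta$ and $j\,d\theta$ on the two input ends, and to $(i+j)\,d\theta$
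on the output end. The energy of an unperturbed solution is the difference of
the actions at its ends. This is zero when all three orbits lie in~$Y_0$.
In that case $du=X_h\otimes\gamma$, so $u$ takes values in~$Y_0$. The same
applies to Floer cylinders. There is no bubbling in an exact symplectic
manifold. Hence, by Gromov--Floer compactness, for sufficiently small
perturbations all solutions contributing to the groups $G_j$ and to the
products between them lie in a given neighbourhood
$U=\{|r-r_0|<\varepsilon\}$. We choose $U$ such that $|h'-1|<1/N$ on it.

The form $\gamma$ has integral periods, so $\gamma=dg$ for some map
$g\co S\rightarrow\R/\Z$. Use the circle action on $U$ to write
$u(z)=g(z)\cdot v(z)$. This Hamiltonian gauge transformation turns the
equation for $u$ into the corresponding equation for~$v$, with $h$ replaced
by $f=h-r$, and with the almost complex structure and the perturbation pulled
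back. It identifies the moduli spaces and their orientation lines, and it
preserves the parity of the indices. Thus $G_j$ is identified with the local
Floer cohomology of $jf$ along~$Y_0$, compatibly with products up to an
overall sign.

The function $f$ has a Morse--Bott minimum along~$Y_0$. For $0<\tau\leq N$,
the only $1$-periodic orbits of $\tau f$ in $U$ are the points of~$Y_0$. By
the invariance of local Floer cohomology we may therefore scale $f$ until it
is $C^2$-small. Then the local Floer cohomology is the Morse cohomology
$H^*(U)=H^*(Y)$, and the product is the cup product.

Finally, a class in $F_0=H^*(W)$ acts by imposing an incidence condition at
a marked point of a Floer cylinder. The relevant cylinders lie in~$U$, so
the same argument identifies this action with the cup product by the
restricted class.
\end{proof}

From now on we identify $G_j$ with $H^*(Y)$. The first connecting
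homomorphism in \eqref{eqn:les} will be written as
\[ \delta\co H^*(Y)\longrightarrow H^*(W).\]
By Lemma~\ref{lem:product}, it satisfies
\begin{equation}
\label{eqn:linear}
\delta\bigl(\rho(a)\cup\beta\bigr)=(-1)^{|a|}\,a\cup\delta(\beta)
\quad\text{for $a\in H^*(W)$, $\beta\in H^*(Y)$.}
\end{equation}

\begin{lem}
\label{lem:factor}
There is a homomorphism $\lambda\co H_*(\Sigma)\rightarrow H^*(W)$ with
\[ \delta(\beta)=\lambda\bigl(p_*(\beta\cap[Y])\bigr).\]
In particular, $\delta(1)=0$.
\end{lem}

\begin{proof}
By Poincar\'e duality we may regard $\delta$ as a map
$H_*(Y)\rightarrow H_*(W,Y)$. The natural map from symplectic homology to its
$S^1$-equivariant version commutes with the exact sequences of the action
filtration~\cite{booa13}. On the constant orbits and on the Morse--Bott
family of simple Reeb orbits, it is the natural map from homology to
equivariant homology, for the trivial action on $(W,Y)$ and for the Reeb
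action on~$Y$, respectively; see~\cite{booa13,kwko16}. Thus we have a
commutative square
\[ \begin{array}{ccc}
H_*(Y) & \stackrel{\delta}{\longrightarrow} & H_*(W,Y)\\[1mm]
{\scriptstyle p_*}\big\downarrow & & \big\downarrow\\[1mm]
H_*(\Sigma) & \longrightarrow & H_*(W,Y)\otimes H_*(\CP^{\infty}).
\end{array}\]
The right-hand arrow is the inclusion of a direct summand. Take $\lambda$ to
be the bottom arrow followed by the projection onto that summand. The last
claim holds because $p_*[Y]\in H_{2n-1}(\Sigma)=0$.
\end{proof}

\begin{lem}
\label{lem:unit}
If $\rho$ is injective and $SH^*(W)=0$, then $1\in H^0(W)$ lies in the image
of~$\delta$.
\end{lem}

\begin{proof}
Since $\delta(1)=0$, there is an even class $s\in F_1$ with $q(s)=1$. By
Lemma~\ref{lem:product}, multiplication by $s^j$ is an isomorphism
$G_1\rightarrow G_{j+1}$. It follows that
\[ \ker(F_j\rightarrow F_{j+1})=\partial(G_{j+1})=s^j\cdot\delta(G_1)
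\quad\text{for all $j\geq 0$.}\]
Let $e_j$ be the image of $1\in F_0$ in~$F_j$. As $SH^*(W)=0$, there is a
largest $j$ with $e_j\neq 0$. For this $j$ we can write $e_j=s^j\cdot a$ with
$a$ in the image of~$\delta$.

Suppose that $j\geq 1$. Then $e_j$ comes from~$F_{j-1}$, so
\[ 0=q(e_j)=q(s^j\cdot a)=\pm\rho(a).\]
The injectivity of $\rho$ gives $a=0$ and hence $e_j=0$, a contradiction.
Therefore $j=0$, which means that $a=1$.
\end{proof}

Now let $W$ come from a K\"ahler polarisation, and choose a general point
$x\in W$. For a class $A\in H_2(M)$ with $L\cdot A=1$, the lines of class $A$
through $x$ are free, and they cannot break. They form a smooth compact
family of dimension $c_1(A)-2$, possibly empty. Its universal curve
represents a class
\[ Z_A\in H_{2c_1(A)-2}(M).\]
The following lemma is the case of a smooth divisor and contact order one in
the work of Ganatra and Pomerleano \cite{gapo20,gapo21}; for monotone
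manifolds see also~\cite{dili19}. It is needed for
Theorem~\ref{thm:kaehler} only.

\begin{lem}
\label{lem:lines}
For a K\"ahler polarisation, the identifications $G_j\cong H^*(Y)$ can be
chosen such that, in addition to Lemmas \ref{lem:product}
and~\ref{lem:factor}, the following holds. The component of $\delta(\beta)$
in $H^0(W)=\Z$ equals
\[ \sum_{L\cdot A=1}\pm\,Z_A\cdot b,\]
where $b$ is the image of $\beta\cap[Y]$ in~$H_*(M)$.
\end{lem}

\begin{proof}
Take the multiplicative identifications of~\cite{gapo20}. For $j=1$, the
class corresponding to $\beta$ is defined by counting Floer caps
$\C\rightarrow M$ that meet $\Sigma$ exactly once, at the origin, with normal
direction constrained to a cycle dual to~$\beta$. Its image under the
connecting homomorphism is, up to sign, the obstruction class
of~\cite{gapo21}. This is the class swept out in $W$ by the holomorphic
spheres of degree one whose point of intersection with $\Sigma$ lies on a
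cycle representing $p_*(\beta\cap[Y])$.

This identity comes from the ends of the one-dimensional spaces of caps, and
it requires no assumption on~$c_1$. Indeed, every non-constant sphere has
positive intersection number with~$\Sigma$. So the only possible bubble is a
single, simple sphere of degree one, attached at the origin to a cap disjoint
from~$\Sigma$.

The component of the obstruction class in $H^0(W)$ counts those spheres that
pass through~$x$. Spheres of degree one have minimal area, and those through
$x$ are not contained in~$\Sigma$. Hence this count does not depend on the
almost complex structure. The integrable structure is regular for it, because
the lines through $x$ are free. This gives the stated formula.
\end{proof}


\section{Proof of Theorem~\ref{thm:duality}}
By (S1), the group $H^k(W,Y)\cong H_{2n-k}(W)$ vanishes for $k\leq n$,
whereas $H^k(W)$ vanishes for $k\geq n$. So the cohomology sequence of the
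pair $(W,Y)$ breaks up into
\[ 0\longrightarrow H^*(W)\stackrel{\rho}{\longrightarrow}H^*(Y)
\stackrel{\tau}{\longrightarrow}H_*(W)\longrightarrow 0,\]
where $\tau(\beta)$ is the image of $\beta\cap[Y]$ in~$H_*(W)$. In
particular, $Y$ is connected and $\rho$ is injective. Observe that
$\tau(\rho(a)\cup\beta)=a\cap\tau(\beta)$.

Since $\delta(1)=0$, equation \eqref{eqn:linear} shows that $\delta$
vanishes on the image of~$\rho$. Thus $\delta=\bar{\delta}\circ\tau$ for a
homomorphism
\[ \bar{\delta}\co H_*(W)\longrightarrow H^*(W),\]
which preserves the parity of degrees. By (S2) and Lemma~\ref{lem:unit},
there is a class $\alpha\in H_{\mathrm{even}}(W)$, not necessarily
homogeneous, with $\bar{\delta}(\alpha)=1$. Using \eqref{eqn:linear} again,
we find
\begin{equation}
\label{eqn:inverse}
\bar{\delta}(a\cap\alpha)=(-1)^{|a|}a
\quad\text{for all homogeneous $a\in H^*(W)$.}
\end{equation}
Hence the cap product with $\alpha$ is a split injection
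$H^*(W)\rightarrow H_*(W)$. These two groups are finitely generated, and by
the universal coefficient theorem they are isomorphic once the grading is
ignored. So the cap product with $\alpha$ is an isomorphism, and so
is~$\bar{\delta}$.

Next we replace $\alpha$ by a homogeneous class. Let $I\subset H^*(W)$ be
the nilpotent ideal spanned by the classes of positive degree, and let
$I\cdot H_*(W)$ be the span of their cap products. By what we have just
shown, $I\cdot H_*(W)=\{u\cap\alpha\co u\in I\}$. Therefore the graded group
$H_*(W)/I\cdot H_*(W)$ is infinite cyclic and generated by~$\alpha$. It must
be concentrated in a single degree, and this degree is even; call it~$2m$.
Let $\mu$ be the component of $\alpha$ in $H_{2m}(W)$. Then
\[ \mu=(1-u)\cap\alpha\quad\text{for some $u\in I$.}\]
Since $1-u$ is invertible in $H^*(W)$, the cap product with $\mu$ is an
isomorphism, too. We have $2m<n$ by~(S1). This proves the first assertion.
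For later use we record a consequence of~\eqref{eqn:inverse}:
\begin{equation}
\label{eqn:mu}
\bar{\delta}(\mu)\equiv 1\pmod{I}.
\end{equation}

We turn to the cohomology of $M$ and~$\Sigma$. As observed in~\cite{gsz21},
condition (S1) gives $H_k(M,\Sigma)\cong H^{2n-k}(W)=0$ for $k\leq n$. Thus
the inclusion induces isomorphisms $H_k(\Sigma)\cong H_k(M)$ for
$k\leq n-1$, a range that contains all the homology of~$W$. The maps
$Y\rightarrow W\rightarrow M$ and $Y\rightarrow\Sigma\rightarrow M$ are
homotopic. So, by Lemma~\ref{lem:factor}, the isomorphism $\bar{\delta}$
factors as
\[ H_*(W)\longrightarrow H_{\leq n-1}(M)\cong H_{\leq n-1}(\Sigma)
\stackrel{\lambda}{\longrightarrow}H^*(W).\]
It follows that $H_k(W)\rightarrow H_k(M)$ is split injective for each~$k$.
Realising the left inverses by a chain map, we see that
$H^k(M)\rightarrow H^k(W)$ is split surjective.

Consequently, the cohomology sequences of the pairs $(M,W)$ and $(M,\Sigma)$
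both break up into split short exact sequences. The relative groups are
\[ H^k(M,W)\cong H^{k-2}(\Sigma),\qquad
H^k(M,\Sigma)\cong H_{2n-k}(W)\cong H^{k-2(n-m)}(W).\]
This yields
\[ H^k(\Sigma)\oplus H^{k-2(n-m)}(W)\;\cong\; H^k(M)\;\cong\;
H^k(W)\oplus H^{k-2}(\Sigma).\]
Finitely generated abelian groups can be cancelled from direct sums. By
induction on $k$ we conclude that
\[ H^k(\Sigma)\cong\bigoplus_{i=0}^{n-m-1}H^{k-2i}(W)\quad\text{and}\quad
H^k(M)\cong\bigoplus_{i=0}^{n-m}H^{k-2i}(W).\]
This completes the proof of Theorem~\ref{thm:duality}.


\section{Proof of Theorem~\ref{thm:kaehler} and Corollary~\ref{cor:list}}
We keep writing $\mu$ for the image of this class in $H_{2m}(M)$. By
\eqref{eqn:mu} and Lemma~\ref{lem:lines}, there is a class $A$ with
$L\cdot A=1$ and
\begin{equation}
\label{eqn:nonzero}
Z_A\cdot\mu\neq 0.
\end{equation}
Comparing dimensions, we get $c_1(A)-1=n-m$, that is, $c_1(A)=c$. In
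particular, there is a free line $C$ with $-K_M\cdot C=c$. Its deformations
form an unsplit family that covers~$M$.

The contraction is obtained by a standard argument, cf.~\cite{bsw92}. For any
$y\in M$, the members of the family passing through $y$ sweep out a subvariety
$V_y$ of dimension at least $c-1$ at~$y$, and all curves in $V_y$ are
numerically proportional to~$C$; see \cite[Chapter~IV]{koll96}. Let $R$ be an
extremal ray with $(K_M+cL)\cdot R\leq 0$. Every rational curve in $R$ has
anticanonical degree at least~$c$. By the Ionescu--Wi\'sniewski
inequality~\cite{wisn91}, a component $V$ of a non-trivial fibre of the
contraction of $R$ has dimension at least $c-1$. For $y\in V$ we get
\[ \dim(V\cap V_y)\geq 2(c-1)-n=n-2m\geq 1,\]
so $R$ is spanned by~$C$. As $(K_M+cL)\cdot C=0$, the cone theorem shows
that $K_M+cL$ is nef and vanishes on this ray only. Let
$\pi\co M\rightarrow B$ be its contraction, which is of fibre type.

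The general fibre $F$ is a Fano manifold covered by lines, with
$-K_F=cL|_F$. Its index is exactly~$c$, since $L\cdot C=1$. Its coindex is
\[ j=\dim F+1-c=m-\dim B,\]
and we have
\begin{equation}
\label{eqn:dim}
\dim F-2j=n-2m+\dim B\geq 1+\dim B.
\end{equation}
This gives the bounds on $\dim B$ in (ii)--(iv). It also shows that
$c>\frac{1}{2}\dim F+1$, so $F$ has Picard number one by~\cite{wisn90}.
Hence $b_2(F)=1$, and $L|_F$ generates the Picard group. If $j=0$, then $F$
is a projective space by the Kobayashi--Ochiai theorem.

We claim that
\begin{equation}
\label{eqn:betti}
b_{2j}(F)>b_{2j-2}(F)\quad\text{if $j\geq 1$.}
\end{equation}
Take $F$ to be the fibre through the general point~$x$. The lines of class
$A$ through $x$ are contracted by~$\pi$, so $Z_A$ is the image of a class in
$H_{2c-2}(F)$. Let $z\in H^{2j}(F;\Q)$ be the Poincar\'e dual of the latter,
and let $\zeta\in H^{2n-2m}(M)$ be the Poincar\'e dual of~$\mu$. Then
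\eqref{eqn:nonzero} reads
\[ \langle\zeta|_F\cup z,[F]\rangle\neq 0.\]
Since $\mu$ is represented in~$W$, the class $\zeta$ restricts to zero
on~$\Sigma$. The cup product with $c_1(L)$ factors through this restriction
\cite{kuwo80,gsz21}, so $\zeta\cup c_1(L)=0$. It follows that $z$ is not in
the image of
\[ \cup\,c_1(L|_F)\co H^{2j-2}(F;\Q)\longrightarrow H^{2j}(F;\Q).\]
This map is injective by \eqref{eqn:dim} and the hard Lefschetz theorem,
which proves~\eqref{eqn:betti}.

As $b_2(F)=1$, the value $j=1$ is impossible. Moreover, for $j\geq 1$ the
fibre $F$ is not a weighted complete intersection, since these have the Betti
numbers of projective space below the middle degree.

If $j=2$, then $\dim F\geq 5$. By Fujita's classification~\cite{fuji90}, a
Fano manifold of coindex $2$ and dimension at least $5$ is a weighted complete
intersection or a linear section of $\Gr(2,5)$. This leaves case~(ii).

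If $j=3$, then $\dim F\geq 7$. By the classification of Mukai and Mella
\cite{muka89,mell99}, a Fano manifold of coindex~$3$, Picard number one and
dimension at least $7$ is a weighted complete intersection, or a linear
section of $S_{10}$ or of $\Gr(2,6)$. In the last case the Lefschetz
hyperplane theorem gives $b_4(F)=b_6(F)=2$, contradicting~\eqref{eqn:betti}.
This leaves case~(iii), and Theorem~\ref{thm:kaehler} is proved.

For Corollary~\ref{cor:list} we list the solutions of $m=j+\dim B\leq 3$
permitted by (i)--(iii). It only remains to see that $\pi$ is a linear
projective bundle when $j=0$ and $m\leq 2$. An elementary contraction of fibre
type maps no divisor to a subset of codimension at least two. So $\pi$ is
equidimensional for $\dim B\leq 2$. An equidimensional morphism from a smooth
variety onto a normal one, with general fibre $(\CP^{n-m},\mathcal{O}(1))$
for a relatively ample line bundle, is a linear projective bundle over a
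smooth base~\cite[Lemma~2.12]{fuji87}.

\begin{rem}
The proof of Poincar\'e duality for $W$ makes no use of the closed
manifold~$M$. It shows the following, in the spirit of the Bott--Samelson
theorem on Zoll metrics. If the contact boundary of a subcritical Stein domain
$W$ of dimension at least $4$ admits a contact form whose Reeb flow is a free
circle action, then $W$ satisfies Poincar\'e duality in an even dimension.
For example, no such contact form exists when $W$ is homotopy equivalent to
an odd-dimensional sphere, or to a wedge of two or more spheres of positive
dimension.
\end{rem}


\begin{thebibliography}{99}

\bibitem{bfs92}
M. C. Beltrametti, M. L. Fania and A. J. Sommese,
On the discriminant variety of a projective manifold,
\textit{Forum Math.} \textbf{4} (1992), 529--547.

\bibitem{bsw92}
M. C. Beltrametti, A. J. Sommese and J. A. Wi\'sniewski,
Results on varieties with many lines and their applications to adjunction
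theory, in: \textit{Complex Algebraic Varieties},
Lecture Notes in Math. \textbf{1507}, Springer (1992), 16--38.

\bibitem{bici01}
P. Biran and K. Cieliebak,
Symplectic topology on subcritical manifolds,
\textit{Comment. Math. Helv.} \textbf{76} (2001), 712--753.

\bibitem{bije13}
P. Biran and Y. Jerby,
The symplectic topology of projective manifolds with small dual,
\textit{Int. Math. Res. Not.} (2013), 4413--4459.

\bibitem{booa13}
F. Bourgeois and A. Oancea,
The Gysin exact sequence for $S^1$-equivariant symplectic homology,
\textit{J. Topol. Anal.} \textbf{5} (2013), 361--407.

\bibitem{ciel02}
K. Cieliebak,
Handle attaching in symplectic homology and the chord conjecture,
\textit{J. Eur. Math. Soc.} \textbf{4} (2002), 115--142.

\bibitem{cioa18}
K. Cieliebak and A. Oancea,
Symplectic homology and the Eilenberg--Steenrod axioms,
\textit{Algebr. Geom. Topol.} \textbf{18} (2018), 1953--2130.

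\bibitem{dili19}
L. Diogo and S. T. Lisi,
Symplectic homology of complements of smooth divisors,
\textit{J. Topol.} \textbf{12} (2019), 967--1030.

\bibitem{ein86}
L. Ein,
Varieties with small dual varieties, I,
\textit{Invent. Math.} \textbf{86} (1986), 63--74.

\bibitem{fuji87}
T. Fujita,
On polarized manifolds whose adjoint bundles are not semipositive,
in: \textit{Algebraic Geometry, Sendai 1985},
Adv. Stud. Pure Math. \textbf{10}, North-Holland (1987), 167--178.

\bibitem{fuji90}
T. Fujita,
\textit{Classification Theories of Polarized Varieties},
London Math. Soc. Lecture Note Ser. \textbf{155},
Cambridge University Press (1990).

\bibitem{gapo20}
S. Ganatra and D. Pomerleano,
Symplectic cohomology rings of affine varieties in the topological limit,
\textit{Geom. Funct. Anal.} \textbf{30} (2020), 334--456.

\bibitem{gapo21}
S. Ganatra and D. Pomerleano,
A log PSS morphism with applications to Lagrangian embeddings,
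\textit{J. Topol.} \textbf{14} (2021), 291--368.

\bibitem{gsz21}
H. Geiges, K. Sporbeck and K. Zehmisch,
Subcritical polarisations of symplectic manifolds have degree one,
\textit{Arch. Math. (Basel)} \textbf{117} (2021), 227--231.

\bibitem{giro17}
E. Giroux,
Remarks on Donaldson's symplectic submanifolds,
\textit{Pure Appl. Math. Q.} \textbf{13} (2017), 369--388.

\bibitem{koll96}
J. Koll\'ar,
\textit{Rational Curves on Algebraic Varieties},
Springer (1996).

\bibitem{kuwo80}
R. S. Kulkarni and J. W. Wood,
Topology of nonsingular complex hypersurfaces,
\textit{Adv. Math.} \textbf{35} (1980), 239--263.

\bibitem{kwko16}
M. Kwon and O. van Koert,
Brieskorn manifolds in contact topology,
\textit{Bull. Lond. Math. Soc.} \textbf{48} (2016), 173--241.

\bibitem{lizh24}
C. Li and Z. Zhou,
K\"ahler compactification of $\C^n$ and Reeb dynamics,
arXiv:2409.10275.

\bibitem{mcsa17}
D. McDuff and D. Salamon,
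\textit{Introduction to Symplectic Topology}, 3rd edition,
Oxford University Press (2017).

\bibitem{mell99}
M. Mella,
Existence of good divisors on Mukai varieties,
\textit{J. Algebraic Geom.} \textbf{8} (1999), 197--206.

\bibitem{muka89}
S. Mukai,
Biregular classification of Fano $3$-folds and Fano manifolds of coindex~$3$,
\textit{Proc. Nat. Acad. Sci. U.S.A.} \textbf{86} (1989), 3000--3002.

\bibitem{ritt13}
A. F. Ritter,
Topological quantum field theory structure on symplectic cohomology,
\textit{J. Topol.} \textbf{6} (2013), 391--489.

\bibitem{uebe19}
P. Uebele,
Periodic Reeb flows and products in symplectic homology,
\textit{J. Symplectic Geom.} \textbf{17} (2019), 1201--1250.

\bibitem{weze94}
J. Weyman and A. Zelevinsky,
Multiplicative properties of projectively dual varieties,
\textit{Manuscripta Math.} \textbf{82} (1994), 139--148.

\bibitem{wisn90}
J. A. Wi\'sniewski,
On a conjecture of Mukai,
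\textit{Manuscripta Math.} \textbf{68} (1990), 135--141.

\bibitem{wisn91}
J. A. Wi\'sniewski,
On contractions of extremal rays of Fano manifolds,
\textit{J. Reine Angew. Math.} \textbf{417} (1991), 141--157.

\end{thebibliography}

\end{document}
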